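\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathcal{Q}}
\def\W{\mathcal{W}}
\def\CC{\mathcal{C}}
\def\B{\mathcal{B}}
\def\V{\mathcal{V}}
\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\ep{\epsilon}
\def\f{\varphi}
\def\g{\gamma}
\def\one{\mathbf{1}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Maximal averages along Lipschitz polynomial fields]{A Note on maximal averages along Lipschitz fields of polynomial hypersurfaces and analytic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weak type $(2,2)$ bound for maximal averages over a field of polynomial hypersurfaces, of any degree and in any dimension, whose coefficients are measurable in the horizontal variables and Lipschitz in the vertical one. Linear terms are allowed and no curvature is assumed. This is the maximal-function counterpart of the Polynomial Carleson theorem.

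The same bound holds for every Lipschitz selection from a compact analytic family of plane curves.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $\Q_{d,m}$ be the space of real polynomials on $\R^m$ of degree at most $d$ that vanish at the origin. A Borel map $z\mapsto Q_z\in\Q_{d,m}$ attaches to each $z=(x,y)\in\R^m\times\R$ the hypersurface $\{(x+t,y+Q_z(t)):t\in\R^m\}$. This paper answers the following question.

\medskip\noindent
{\bf Problem.} {\it Let $0<r_0\le\infty$ and assume that
\begin{equation}\label{lip}
|Q_{(x,y)}(t)-Q_{(x,y')}(t)|\le\tfrac12|y-y'|\qquad\text{for all }x,y,y'\text{ and }|t|\le r_0 .
\end{equation}
Define
\[
M_Qf(x,y):=\sup_{0<r<r_0}\ r^{-m}\int_{|t|\le r}|f(x+t,\,y+Q_{(x,y)}(t))|\,dt .
\]
Is it true that, for all $\lambda>0$,
\begin{equation}\label{weak}
|\{M_Qf>\lambda\}|\le C_{d,m}\,\lambda^{-2}\|f\|_2^2\ ?
\end{equation}}

Two lines of work lead to this problem. The first concerns the singular integral
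\[
H_Qf(x,y)=\mathrm{p.v.}\int f(x+t,y+Q_{(x,y)}(t))\,K(t)\,dt ,
\]
with $K$ a Calder\'on--Zygmund kernel. If $Q$ does not depend on $y$, the Fourier transform in $y$ identifies the $L^2$ bound for $H_Q$ with the $L^2$ bound for the Polynomial Carleson operator. That bound was conjectured by Stein and proved by Lie and Zorin-Kranich (\cite{L1}, \cite{ZK}, \cite{L2}). Plancherel's theorem gives no such reduction for the supremum in $M_Q$.

The second concerns vector fields. For $m=d=1$ and a Lipschitz slope, \eqref{weak} is Zygmund's conjecture as formulated in \cite{LL}; see \cite{DP} and \cite{Zh} for recent accounts. Analytic fields were treated in \cite{Bo} and \cite{SS}, and smooth fields with curvature in \cite{CNSW}. Lacey and Li \cite{LLK} bounded the maximal function over rectangles whose direction is taken by a Lipschitz field on a fixed proportion of the rectangle. The singular integral with $m=d=1$ was bounded by Bateman and Thiele \cite{BT} for one-variable fields, and recently on $L^2$ for Lipschitz fields in \cite{OAI}.

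For rough coefficients and $d\ge2$, the maximal estimates that we know of exclude the linear term, so that curvature is available; see \cite{GHLR} and \cite{L3}. Curves with both a linear and a higher order term, and their link with the Polynomial Carleson operator, are discussed in \cite{G}. For that case we know of no earlier bound for $M_Q$ on any $L^p$ with $p<\infty$, even when $Q$ is independent of $y$.

\medskip\noindent
{\bf Main Theorem.} {\it Estimate \eqref{weak} holds for all $d$ and $m$. Hence $M_Q$ is bounded on $L^p(\R^{m+1})$ for $2<p\le\infty$.}

\medskip
The proof also covers nonlinear families of curves.

\begin{cor}\label{an}
Let $K\subset\R^N$ be compact and let $\Gamma(a,p)$ be real analytic near $K\times[0,1]$. Let $a:[0,1]\times\R\to K$ be Borel, and Lipschitz in $y$ uniformly in $x$. Then, for some $r_0>0$, the operator
\[
f\mapsto\sup_{0<r<r_0}\frac1r\int_{x-r}^{x+r}\big|f\big(p,\,y+\Gamma(a(x,y),p)-\Gamma(a(x,y),x)\big)\big|\,dp
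\]
maps $L^2(\R^2)$ to $L^{2,\infty}([\frac14,\frac34]\times\R)$.
\end{cor}

In local coordinates this applies to geodesics issuing along a Lipschitz vector field on an analytic surface, and to circular arcs with Lipschitz tangent and curvature.

\begin{obs}
If $Q$ depends only on $x$, one may take $r_0=\infty$, and measurability is the only assumption. In general \eqref{weak} implies that the normalized averages of any $f\in L^2_{loc}$ converge to $f$ almost everywhere as $r\to0$. The Lipschitz condition cannot be replaced by a H\"older condition, already for lines; see \cite{LL}.
\end{obs}

The class \eqref{lip} is invariant under the shears $(x,y)\mapsto(x,y+q(x))$ with $\deg q\le d$. This is the geometric form of polynomial modulation invariance. Thus a curve can neither be assumed curved nor be replaced by its tangent line, and the angle between two curves depends on the scale at which it is measured. Our proof is a positive $TT^*$ argument with three ingredients:
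\begin{enumerate}
\item a notion of \emph{mass} that measures the popularity of a slope along all curves close to a given one, on all larger intervals;
\item a count of the angles at which this mass jumps;
\item a packing estimate for the intervals on which a measurable function agrees with a polynomial having a zero.
\end{enumerate}
The sources of the ideas that we borrow are listed in the Remarks section.

\section{\bf Notations and families of curves}

\subsection{The planar case}

Fix $d\ge1$ and $B,L\ge1$.

\begin{dfn}[\textsf{Families of finite order}]
A function on $[0,1]$ is \emph{tame} if it equals $\Pi g$, where $\Pi$ is a real polynomial of degree at most $d$, and $g\in C^1$ satisfies $1\le g\le B$ and $|g'|\le B$. A family $\W\subset C^1([0,1])$ has \emph{order $(d,B)$} if $w-w^*-v$ is tame for all $w,w^*\in\W$ and $v\in\R$.
\end{dfn}

The letters $c,C$ denote positive constants depending only on $d,B,L$. The Markov and Remez inequalities (see \cite{BE}) give, for a tame $V\ne0$, an interval $J\subseteq[0,1]$ and $t>0$,
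\begin{gather}
\sup_J|V'|\le C|J|^{-1}\sup_J|V|,\label{markov}\\
|\{p\in J:\ |V(p)|\le t\sup\nolimits_J|V|\}|\le Ct^{1/d}|J|.\label{remez}
\end{gather}

Both results of the Introduction follow from the next theorem.

\begin{thm}\label{plane}
Let $\W$ have order $(d,B)$. Let $z\mapsto w_z$ be a Borel map from $[0,1]\times\R$ to $\W$ such that
\begin{equation}\label{lipw}
\sup_{[0,1]}|w_{(x,y)}-w_{(x,y')}|\le L|y-y'| .
\end{equation}
For $z=(x,y)$ put $\g_z(p):=y+\int_x^pw_z$. Then the operator
\[
Mf(z):=\sup_{0<r\le1/(4L)}\frac1r\int_{x-r}^{x+r}|f(p,\g_z(p))|\,dp
\]
maps $L^2([0,1]\times\R)$ to $L^{2,\infty}([\frac14,\frac34]\times\R)$, with norm bounded in terms of $d,B,L$.
\end{thm}

\subsection{The general dimensional case}

We deduce the Main Theorem by the method of rotations. By monotone convergence and a dilation in $x$ we may take $r_0=1$. For fixed $|t|\le1$, the map $(x,y)\mapsto(x+t,y+Q_{(x,y)}(t))$ is a bijection that distorts measure by a factor at most $2$. So the average of radius $1$ is bounded on $L^2$, and it controls all radii $r\ge1/(4d^2)$. The supremum over the smaller radii is at most $\int_{S^{m-1}}M^\omega f\,d\omega$, where
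\[
M^\omega f(x,y):=\sup_{r\le1/(4d^2)}\frac1r\int_0^r|f(x+s\omega,\,y+Q_{(x,y)}(s\omega))|\,ds .
\]
The operator $M^\omega$ acts separately in each vertical plane parallel to $\omega$. There its curves have polynomial slopes, which form a family of order $(d,1)$. By \eqref{lip} and Markov's inequality, \eqref{lipw} holds on every unit interval with $L=d^2$. Apply Theorem \ref{plane} on the intervals $[j/2,j/2+1]$, $j\in\Z$, sum in $j$ and integrate over the planes. This bounds $M^\omega$ uniformly in $\omega$. Since $L^{2,\infty}$ is normable, we may integrate in $\omega$.

\subsection{Analytic families}

We deduce Corollary \ref{an} by a standard argument (compare \cite{Bo}, \cite{RY}). Put $W=\partial_p\Gamma$ and fix $p_0\in[\frac14,\frac34]$. It suffices to show that $\{W(a,\cdot)\}_{a\in K}$ has finite order on an interval centered at $p_0$. One then rescales that interval, applies Theorem \ref{plane}, and uses compactness in $p_0$.

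Let $F_b=W(a,\cdot)-W(a^*,\cdot)-v$, with $b=(a,a^*,v)$. For large $|v|$ this is tame with $\Pi$ constant. The remaining $b$ form a compact set. For some small $R>0$, the function $F_b(\zeta)=\sum_jc_j(b)(\zeta-p_0)^j$ is holomorphic and bounded for $b$ in a complex neighborhood of that set and $|\zeta-p_0|<2R$. Near each $b$, finitely many $c_j$ generate the ideal of all of them. Cartan's theorem on division with bounds \cite[Ch.~II, \S D]{GR} and compactness give $j_0$ and $A$ such that
\[
|c_j(b)|\le A(2R)^{-j}\max_{i\le j_0}|c_i(b)|\qquad\text{for all }j\text{ and }b .
\]

Normalize each $F_b\ne0$ so that this maximum is $1$. These functions are uniformly bounded for $|\zeta-p_0|\le3R/2$, and no sequence of them tends to $0$. By Hurwitz's theorem they have boundedly many zeros in $|\zeta-p_0|\le R$. Divide by the monic polynomial with these zeros, which is real. The quotients are uniformly bounded, have no zeros in $|\zeta-p_0|<R$, and do not accumulate at $0$. By Hurwitz's theorem again, their moduli are uniformly bounded below for $|\zeta-p_0|\le R/2$. This is the required factorization.

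\medskip
The rest of the paper proves Theorem \ref{plane}.

\section{\bf Discretization}

Let $D$ be a large integer depending only on $d,B,L$, and put
\[
\d_n:=2^{-n},\qquad\ep_n:=2^{-Dn}\qquad(n\ge0).
\]
The constants $c,C$ do not depend on $D$, so we may use inequalities such as $C\ep_n<\ep_n^{1/2}$ for $n\ge1$. The constants implicit in $\lesssim$ may depend on $D$.

For $|p-x|\le1/(2L)$, condition \eqref{lipw} gives
\begin{equation}\label{bilip}
\tfrac12(y-y')\le\g_{(x,y)}(p)-\g_{(x,y')}(p)\le\tfrac32(y-y')\qquad(y\ge y').
\end{equation}
In particular the average of radius $1/(4L)$ is bounded on $L^2$.

Let $f\ge0$ be Borel. Up to a constant, $Mf$ is dominated by the supremum of the averages over $s/2\le|p-x|\le s$. By the previous remark we may assume $s\le\ep_1/12$. The interval $[x-s,x+s]$ lies in an interval of length at most $12s$ from one of two shifted dyadic grids. We fix one grid.

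By linearization and monotone convergence we reach the following situation. We have a bounded Borel set $E\subset[\frac14,\frac34]\times\R$. We also have a Borel map, with finitely many values, that assigns to $z=(x,y)\in E$ a dyadic interval $I(z)\ni x$ with $|I(z)|\le\ep_1$. Put
\[
I^*(z):=\{p\in I(z):|p-x|\ge|I(z)|/24\},\qquad
Tf(z):=\frac1{|I(z)|}\int_{I^*(z)}f(p,\g_z(p))\,dp .
\]
We must show that
\begin{equation}\label{goal}
Tf>\lambda\ \text{ on }E\quad\Longrightarrow\quad|E|\lesssim\lambda^{-2}\|f\|_2^2 .
\end{equation}

For $|p-x|\le\ep_1$ and $s\in\R$, let $z(x,p,s)$ be the unique point $z=(x,y)$ with $\g_z(p)=s$. For a Borel set $S\subseteq E$ define, at every point,
\begin{equation}\label{defh}
h_S(p,s):=\int_{|x-p|\le\ep_1}\one_S(z)\,\frac{\one_{I^*(z)}(p)}{|I(z)|}\,dx,\qquad z=z(x,p,s).
\end{equation}
The change of variable $s=\g_{(x,y)}(p)$ and \eqref{bilip} give, for Borel $g\ge0$,
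\begin{equation}\label{dual}
\frac12\int_STg\le\int h_S\,g\le\frac32\int_STg .
\end{equation}

\section{\bf Quantifying the interactions between curves}

Let $\CC$ be the set of all primitives of elements of $\W$. We call them \emph{curves}. Let $u(z):=w_z(x)$ be the slope of the field at $z$. Define the \emph{mismatch} along a curve $\ell$ by
\[
\Theta_\ell(p):=u(p,\ell(p))-\ell'(p),\qquad\theta_\ell:=|\Theta_\ell| .
\]
For an interval $I$ write $\|q\|_I:=\sup_I\big(|q'|+|q|/|I|\big)$. By \eqref{lipw}, any two curves satisfy
\begin{equation}\label{transfer}
|\Theta_\ell-\Theta_{\ell^*}-(\ell^*-\ell)'|\le L|\ell^*-\ell| .
\end{equation}
In particular $|\theta_\ell-\theta_{\ell^*}|\le\|\ell-\ell^*\|_I$ on $I$ if $|I|\le\ep_1$.

\subsection{Crossing a fixed curve}

Fix a curve $\ell$, and write $\Theta=\Theta_\ell$ and $\theta=\theta_\ell$. Let
\[
z_x(p)=(x,y_x(p)):=z(x,p,\ell(p)).
\]
This is the point above $x$ whose curve crosses $\ell$ at $p$. For $S\subseteq E$ put
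\[
\nu_x(S):=\int\one_S(z_x(p))\frac{\one_{I^*(z_x(p))}(p)}{|I(z_x(p))|}\,dp,\qquad
\nu(S):=\int\nu_x(S)\,dx=\int h_S(p,\ell(p))\,dp .
\]
For each dyadic $I$ we have the trivial bound
\begin{equation}\label{single}
\nu_x(\{z\in E:I(z)=I\})\le1 .
\end{equation}

Let $\f_x:=\g_{(x,\ell(x))}-\ell$, so that $\f_x(x)=0$ and $\f_x'(x)=\Theta(x)$. If $\f_x=0$, then $z_x(p)$ does not depend on $p$, and $\nu_x(E)\le1$. Otherwise, for $I\ni x$, define the \emph{angle} $\a(x,I)\in2^\Z$ by
\[
16\sup_I|\f_x'|<\a(x,I)\le32\sup_I|\f_x'| .
\]
Call $(x,I)$ \emph{flat} if $\sup_I|\f_x'-\Theta(x)|\le\theta(x)/2$.

\begin{lem}[\textsf{Crossing estimates}]\label{cross}
Let $\f_x\ne0$, $x\in I$, $|I|\le\ep_1$ and $\a=\a(x,I)$.
\begin{enumerate}
\item[(a)] We have $\theta(x)<\a/4$. If $z=z_x(p)$ with $p\in I$, then
\[
\|\g_z-\ell\|_I<\a/4,\qquad\sup_I|(\g_z-\ell)'-\f_x'|\le L|I|\a .
\]
\item[(b)] If $(x,I)$ is flat, then $\int_Ig(y_x(p))\,dp\le C\a^{-1}\int g$ for all Borel $g\ge0$.
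\item[(c)] With $\rho(z):=|I(z)|\,\a(x,I(z))$, every Borel $S\subseteq E$ satisfies
\[
\nu_x(S)\le C+C\int\one_S(x,y)\,\frac{\one_{\{|y-\ell(x)|\le\rho(x,y)\}}}{\rho(x,y)}\,dy .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $a=\sup_I|\f_x'|$, so that $\theta(x)\le a<\a/16$. By \eqref{bilip},
\[
|y_x(p)-\ell(x)|\le2|\f_x(p)|\le2a|I| .
\]
So \eqref{lipw} gives $|(\g_z-\ell)'-\f_x'|\le2La|I|\le a$. As $\g_z-\ell$ vanishes at $p$, we get $\|\g_z-\ell\|_I\le4a$.

(b) Suppose that $|\f_x'|\ge c\a$ on an interval $P\subseteq I$. Let $p,p'\in P$, $z=z_x(p)$ and $z'=z_x(p')$. By \eqref{bilip} and (a), for $D$ large,
\[
\tfrac32|y_x(p)-y_x(p')|\ge|\g_z(p')-\g_{z'}(p')|=|(\g_z-\ell)(p')|\ge\tfrac c2\a|p-p'| .
\]
Therefore
\begin{equation}\label{push}
\int_Pg(y_x(p))\,dp\le C\a^{-1}\int g .
\end{equation}
In the flat case $|\f_x'|\ge a/3$ on all of $I$, so we may take $P=I$.

(c) Write $\f_x'=\Pi g$. For all but $C$ dyadic intervals $I\ni x$, no complex root $\zeta$ of $\Pi$ satisfies $|I|/48\le|\zeta-x|\le2|I|$. For such an $I$, every root satisfies $|p'-\zeta|\le C|p-\zeta|$ whenever $p,p'\in I$ and $|p-x|\ge|I|/24$. Hence $|\f_x'(p)|\ge c\,\a(x,I)$ for these $p$, which form at most two intervals. Apply \eqref{push} to them, recall that $|y_x(p)-\ell(x)|\le|I|\a(x,I)$, and sum over $I$. For the remaining $I$ use \eqref{single}.
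\end{proof}

\subsection{Control over a prescribed width}

The integral in (c) is harmless if $\rho$ is known in advance, independently of $\ell$. Let $M_y$ be the Hardy--Littlewood maximal operator in the vertical variable.

\begin{lem}\label{select}
Let $\rho:E\to2^\Z\cup\{\infty\}$ be Borel and let $\Lambda>0$. There is a Borel set $E_{\rho,\Lambda}$ of measure at most $C\Lambda^{-80}|E|$ such that, for all $x$ and $s$,
\[
\int\one_{E\setminus E_{\rho,\Lambda}}(x,y)\,\frac{\one_{\{|y-s|\le\rho(x,y)\}}}{\rho(x,y)}\,dy\le\Lambda .
\]
\end{lem}

\begin{proof}
Let $G(x,s):=\int\one_E(x,y)\,\rho(x,y)^{-1}\one_{\{|y-s|\le2\rho(x,y)\}}\,dy$. For $g\ge0$ we have $\int Gg\le4\int_EM_yg$. By duality $\|G\|_{80}\le C|E|^{1/80}$. Take $E_{\rho,\Lambda}:=\{G>\Lambda\}$.

Fix $x,s$ and $\rho_0>0$. Among the $y$ that contribute to the integral and have $\rho(x,y)\ge\rho_0$, choose $y_1$ with the least value of $\rho$. All of them satisfy $|y-y_1|\le2\rho(x,y)$. So they contribute at most $G(x,y_1)\le\Lambda$. Let $\rho_0\to0$.
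\end{proof}

\subsection{Packing of tangencies}

Fix also a dyadic interval $I_0\subseteq[0,1]$, and let $n\ge1$. Consider the nonzero functions $V=w-\ell'$ with $w\in\W$. We say that $V$ \emph{fits} on a dyadic interval $J\subseteq I_0$ if
\[
\big|\{p\in J:\ |\Theta(p)-V(p)|\le\ep_n^{1/2}\sup\nolimits_J|V|\}\big|\ge\d_n^2|J| .
\]
Let $Z_n(J)$ be the union, over all $V$ that fit on $J$, of the relatively open sets
\[
\{p\in J:\ |V(p)|<\ep_n^{1/2}\sup\nolimits_J|V|\}.
\]

\begin{lem}\label{pack}
If $D$ is large, then $\sum_{J\subseteq I_0}|Z_n(J)|\le\d_n^2|I_0|$.
\end{lem}

\begin{proof}
Put $\tau=\d_n^2$ and $\eta=\ep_n^{1/2}$. For $\sigma\in2^\Z$ let $\V(J,\sigma)$ consist of the $V$ that fit on $J$ and satisfy
\[
\sigma/2<\sup_J|V|\le\sigma,\qquad\inf_J|V|<\eta\sigma .
\]
Only such $V$ contribute to $Z_n(J)$. The set $F_V:=\{p\in J:|\Theta-V|\le\eta\sigma\}$ has measure at least $\tau|J|$.

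\emph{Step 1: one pair $(J,\sigma)$.} Choose a maximal family $V_1,\dots,V_k$ in $\V(J,\sigma)$ with $|F_{V_i}\cap F_{V_j}|\le\tau^2|J|/2$ for $i\ne j$. Then $k\le2/\tau$. Indeed, by inclusion-exclusion, $\lceil2/\tau\rceil$ such sets would have a union of measure greater than $|J|$.

By maximality, each $V\in\V(J,\sigma)$ satisfies $|V-V_i|\le2\eta\sigma$ on a set of measure at least $\tau^2|J|/2$, for some $i$. By \eqref{remez}, $\sup_J|V-V_i|\le C\tau^{-2d}\eta\sigma$. So the contribution of $\V(J,\sigma)$ to $Z_n(J)$ lies in $\bigcup_i\{|V_i|\le C\tau^{-2d}\eta\sigma\}$. By \eqref{remez} again, it has measure at most $C\tau^{-3}\eta^{1/d}|J|$.

\emph{Step 2: packing the pairs.} Let $V\in\V(J,\sigma)$. For every $v\in\R$ we have $\sup_J|V-v|\ge\sigma/8$. By \eqref{remez} there is $b=c\tau^d$ such that
\begin{equation}\label{spread}
|\{p\in J:|V-v|\le3b\sigma\}|\le\tau|J|/4\qquad\text{for all }v\in\R .
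\end{equation}
For $D$ large, $\eta\le b$. By \eqref{markov} there is an integer $j\le Cn$, independent of $V,J,\sigma$, such that $V$ oscillates by at most $b\sigma$ on each dyadic subinterval of length $2^{-j}|J|$. Call these subintervals cells. Let $\Delta_Jg$ be the function that equals, on each cell, the mean of $g$ on the cell minus its mean on $J$, and vanishes off $J$. Orthogonality of the Haar functions gives $\sum_J\|\Delta_Jg\|_2^2\le j\|g\|_2^2$.

Partition $\{b\sigma\le|v|\le2\sigma\}$ into at most $C/b$ intervals $\omega$ of length at most $b\sigma$, independently of $J$ and $V$. Let $G_\omega:=\{p\in I_0:\Theta(p)\in\omega\}$. Let $U_\omega$ be the union of the cells that meet $F_V\cap G_\omega$. On $U_\omega$ the function $V$ is within $3b\sigma$ of a fixed point of $\omega$, so $|U_\omega|\le\tau|J|/4$ by \eqref{spread}.

Each point of $F_V$ with $|V|>3b\sigma$ lies in some $U_\omega\cap G_\omega$. By \eqref{spread}, these points have measure at least $3\tau|J|/4$. Hence
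\[
\sum_\omega\int_{U_\omega}\Delta_J\one_{G_\omega}
=\sum_\omega|U_\omega\cap G_\omega|-\sum_\omega|U_\omega|\frac{|G_\omega\cap J|}{|J|}\ge\frac\tau2|J| .
\]
By Cauchy--Schwarz, $|J|\le C\tau^{-2}b^{-1}\sum_\omega\|\Delta_J\one_{G_\omega}\|_2^2$. Now sum over $J$ and $\sigma$. A point satisfies $b\sigma\le\theta\le2\sigma$ for at most $Cn$ values of $\sigma$, so
\[
\sum_{(J,\sigma):\,\V(J,\sigma)\ne\emptyset}|J|\le Cn^2\tau^{-2-d}|I_0| .
\]

The two steps give the bound $Cn^2\tau^{-5-d}\eta^{1/d}|I_0|$. For $D$ large this is at most $\d_n^2|I_0|$ for all $n\ge1$.
\end{proof}

\section{\bf The proof of the main theorem}

\begin{dfn}[\textsf{Mass relative to an environment}]\label{mass}
Let $z\in E$, let $J$ be dyadic with $I(z)\subseteq J\subseteq[0,1]$, and let $\b>0$. The \emph{mass} of $z$ at angle $\b$ relative to $J$ is
\[
A(z,J,\b):=\sup\frac{|\{p\in J':\theta_{\ell^*}(p)<\b\}|}{|J'|} .
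\]
The supremum runs over all dyadic $J'$ with $I(z)\subseteq J'\subseteq J$ and all curves $\ell^*$ with $\|\g_z-\ell^*\|_{I(z)}<\b$.
\end{dfn}

The mass is nondecreasing in $J$ and in $\b$. By \eqref{transfer} and the strict inequalities, $\ell^*$ may be restricted to a countable $C^1$-dense subset of $\CC$. So the mass is Borel in $z$.

\begin{dfn}[\textsf{Jumps}]
Let $n\ge1$. A number $\b\in2^\Z$ is an \emph{$n$-jump} of $z$ if, for some $J$,
\[
A(z,J,\b)>\d_n\qquad\text{and}\qquad A(z,J,\ep_n\b)\le\d_n^{5/4}.
\]
\end{dfn}

Taking $\ell^*=\g_z$ and $J'=I(z)$ shows that $A(z,J,\ep_n\b)\to1$ as $\b\to\infty$, uniformly in $J$. So the $n$-jumps of $z$ are bounded above. Let $\b_{n,k}(z)$ be the $k$-th largest one, and put $\b_{n,k}(z)=\infty$ if there are fewer than $k$.

\subsection{Removing the exceptional sets}

Let $R_n(z)$ be the union of those sets
\[
\{p\in I(z):\theta_{\g_z}(p)<\b\},\qquad\b\in2^\Z,
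\]
that have measure at most $2\d_n|I(z)|$. They are nested, so $|R_n(z)|\le2\d_n|I(z)|$. Define $H_n$ by formula \eqref{defh} for $h_E$, with $R_n(z)$ in place of $I^*(z)$. As in \eqref{dual}, $\|H_n\|_1\le3\d_n|E|$.

Let $\Lambda_0$ be a large constant. For all $n,k\ge1$ remove from $E$:
\begin{itemize}
\item the set $\{M_yH_n>\Lambda_0\d_n^{1/2}\}$, of measure at most $C\Lambda_0^{-1}\d_n^{1/2}|E|$;
\item the set $E_{\rho,\Lambda}$ of Lemma \ref{select}, with $\rho(z)=|I(z)|\b_{n,k}(z)$ and $\Lambda=\Lambda_0(k/\d_n)^{1/40}$, of measure at most $C\Lambda_0^{-80}k^{-2}\d_n^2|E|$.
\end{itemize}
We fix $\Lambda_0$ so that the remaining set $E'$ has $|E'|\ge|E|/2$. By construction,
\begin{equation}\label{sel1}
M_yH_n\lesssim\d_n^{1/2}\quad\text{on }E' .
\end{equation}
By Lemma \ref{cross}(c), for \emph{every} curve $\ell$ and every $x$ with $\f_x\ne0$,
\begin{equation}\label{sel2}
\nu_x\big(\{z\in E':\a(x,I(z))=\b_{n,k}(z)\}\big)\lesssim(k/\d_n)^{1/40}.
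\end{equation}

\subsection{Main Proposition}

Write $E'(I_0):=\{z\in E':I(z)\subseteq I_0\}$.

\medskip\noindent
{\bf Main Proposition.} {\it For every curve $\ell$ and every dyadic $I_0\subseteq[0,1]$ with $|I_0|\le\ep_1$,
\[
\int_{I_0}h_{E'(I_0)}(p,\ell(p))\,dp\lesssim|I_0| .
\]}

This implies Theorem \ref{plane}. Indeed, split $h:=h_{E'}=\sum_rh_r$ according to the length $r=|I(z)|$. If $|I_0|=r$ and $p\in I_0$, then $\sum_{r'\le r}h_{r'}(p,\cdot)=h_{E'(I_0)}(p,\cdot)$. By \eqref{dual} and the Main Proposition with $\ell=\g_z$,
\[
\int h^2\le2\sum_r\int h_r\sum_{r'\le r}h_{r'}
\le3\int_{E'}\frac1{|I(z)|}\int_{I(z)}h_{E'(I(z))}(p,\g_z(p))\,dp\,dz\lesssim|E| .
\]
Hence $\lambda|E|/2\le\int_{E'}Tf\le2\|h\|_2\|f\|_2\lesssim|E|^{1/2}\|f\|_2$, which is \eqref{goal}.

\subsection{Reduction of the main proposition}

Let $\mathcal K$ be the best constant in the Main Proposition for the given set $E'$. It is finite by \eqref{single}, since only finitely many intervals $I(z)$ occur. Fix $\ell$ and $I_0$. We must estimate $\nu(E'(I_0))$. Put
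\[
\Omega:=\bigcup_{n\ge1}\ \bigcup_{J\subseteq I_0}Z_n(J).
\]
By Lemma \ref{pack}, $|\Omega|\le|I_0|/3$. Applying the definition of $\mathcal K$ to the maximal dyadic intervals in $\Omega$ gives
\begin{equation}\label{absorb}
\nu(\{z\in E':I(z)\subseteq\Omega\})\le\mathcal K|I_0|/3 .
\end{equation}
The points with $\f_x=0$ contribute at most $|I_0|$.

Call $z=(x,y)\in E'(I_0)$ \emph{active} if $\f_x\ne0$, if $I(z)\not\subseteq\Omega$, and if $z=z_x(p)$ for some $p\in I(z)$. Only active points remain. For such a point we write $I=I(z)$ and $\a=\a(x,I)$, and Lemma \ref{cross}(a) applies.

Let $J_n=J_n(x)$ be the largest dyadic interval with $x\in J_n\subseteq I_0$ and $|J_n|\le\ep_n$. The \emph{level} of an active point is the least $n\ge1$ such that
\[
|I|>\ep_n\qquad\text{or}\qquad A(z,J_n,\a)>\d_n .
\]
A point of level $n$ satisfies
\begin{equation}\label{level}
|I|\le\ep_{n-1},\qquad A(z,J_{n-1},\a)\le2\d_n .
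\end{equation}
This is trivial for $n=1$ and follows from minimality otherwise.

The intervals $J_{n-1}(x)$ partition $I_0$. Let $\B_n$ be the union, over the intervals $J$ of this partition, of all sets $J\cap\{\theta<\b\}$, $\b\in2^\Z$, of measure at most $2\d_n|J|$. Then $|\B_n\cap J|\le2\d_n|J|$. Since $\|\g_z-\ell\|_I<\a$, we may take $\ell^*=\ell$ in the mass in \eqref{level}. Thus a point of level $n$ satisfies
\begin{equation}\label{quant}
x\in J_{n-1}\cap\{\theta<\a\}\subseteq\B_n .
\end{equation}

We divide the points of level $n$ into four classes:
\begin{itemize}
\item $S_n^{\rm top}$: those with $|I|>\ep_n$;
\item $S_n^{\rm jump}$: those with $|I|\le\ep_n$ and $A(z,J_n,\ep_n\a)\le\d_n^{5/4}$;
\item $S_n^{\rm flat}$: those with $|I|\le\ep_n$, $A(z,J_n,\ep_n\a)>\d_n^{5/4}$ and $(x,I)$ flat;
\item $S_n^{\rm bent}$: those with $|I|\le\ep_n$, $A(z,J_n,\ep_n\a)>\d_n^{5/4}$ and $(x,I)$ not flat.
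\end{itemize}

\medskip\noindent
{\bf Proposition 1} [\textsf{Control over the jumps}]\quad $\nu(S_n^{\rm jump})\lesssim n^2\d_n^{1/10}|I_0|$.

\medskip\noindent
{\bf Proposition 2} [\textsf{Control over the flat crossings}]\quad $\nu(S_n^{\rm flat})\lesssim n\,\d_n^{1/4}|I_0|$.

\medskip\noindent
{\bf Proposition 3} [\textsf{Control over the remaining crossings}]\quad $\nu(S_n^{\rm top}\cup S_n^{\rm bent})\lesssim n\,\d_n|I_0|$.

\medskip
These bounds are summable in $n$. Together with \eqref{absorb} they give $\mathcal K\le\mathcal K/3+O(1)$, which proves the Main Proposition.

\section{\bf The proofs of Propositions 1, 2 and 3}

Fix $n$ and write $\d=\d_n$, $\ep=\ep_n$. For $\b\in2^\Z$ let
\[
X_\b:=\{p\in I_0:\ \ep\b\le\theta(p)\le3\b/\ep\},\qquad\text{so that}\quad\sum_\b\one_{X_\b}\lesssim n .
\]
The next lemma transfers information about the mass to the fixed curve $\ell$. It is the reason for removing $\Omega$.

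\begin{lem}[\textsf{Comparison}]\label{comp}
Let $z$ be active, and let $J$ be dyadic with $I\subseteq J\subseteq I_0$ and $|J|\le\ep$. Let $\ell^*$ be a curve with $\|\g_z-\ell^*\|_I<\b$, and suppose that $F:=J\cap\{\theta_{\ell^*}<\b\}$ has measure at least $\d^2|J|$. Put
\[
V=(\ell^*-\ell)',\qquad\sigma=\sup_J|V|,\qquad\mu=\max(\a,\b).
\]
Then $\sigma<\mu/\ep$, and
\begin{equation}\label{fit}
|\Theta-V|\le\b+C\ep(\mu+\sigma)\qquad\text{on }F .
\end{equation}
\end{lem}

\begin{proof}
We have $\|\ell^*-\ell\|_I<2\mu$, so $\sup_J|\ell^*-\ell|\le\ep(2\mu+\sigma)$. Now \eqref{fit} follows from \eqref{transfer}.

Suppose that $\sigma\ge\mu/\ep$. Then the right side of \eqref{fit} is at most $C\ep\sigma\le\ep^{1/2}\sigma$, so $V$ fits on $J$. Also $|V|<2\mu<\ep^{1/2}\sigma$ on $I$. Hence $I\subseteq Z_n(J)\subseteq\Omega$, which is impossible for an active point.
\end{proof}

\subsection{Proof of Proposition 1}

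For $\b\in2^\Z$ consider the dyadic $J'\subseteq I_0$ with
\begin{equation}\label{jw}
|J'\cap X_\b|\ge\d|J'|/8,\qquad|J'\cap\{\theta<\ep\b\}|\le\d^{5/4}|J'| .
\end{equation}
Let $Y_\b$ be the union of the corresponding sets $J'\cap\{\theta<\ep\b\}$, and let $N:=\sum_\b\one_{Y_\b}$. Summing over the maximal intervals with \eqref{jw} gives $|Y_\b|\le8\d^{1/4}|X_\b|$. Thus
\[
\int N\lesssim n\,\d^{1/4}|I_0| .
\]
Moreover $N\le64\,\d^{-2}\sum_\b(M_0\one_{X_\b})^2$, where $M_0$ is the uncentered Hardy--Littlewood operator on the line. This operator is bounded on $L^4(\ell^2)$ by \cite{FS}, so $\int N^2\lesssim n^2\d^{-4}|I_0|$. By H\"older's inequality,
\begin{equation}\label{moment}
\int N^{41/40}\le\Big(\int N\Big)^{39/40}\Big(\int N^2\Big)^{1/40}\lesssim n^2\d^{23/160}|I_0| .
\end{equation}

Let $z\in S_n^{\rm jump}$. Then $\a$ is an $n$-jump of $z$, with the interval $J_n$. So $\a=\b_{n,k}(z)$ for some $k$. We claim that
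\begin{equation}\label{rank}
k\le Dn+N(x).
\end{equation}
There are $Dn$ powers of $2$ in $[\a,\a/\ep)$. It therefore suffices to show that $x\in Y_\b$ for every $n$-jump $\b\ge\a/\ep$ of $z$.

Let $J$ be an interval for which $\b$ is a jump. If $J\supseteq J_n$, monotonicity gives $A(z,J,\ep\b)\ge A(z,J_n,\a)>\d$, a contradiction. So $J\subseteq J_n$. Since $A(z,J,\b)>\d$, there are $J'$ with $I\subseteq J'\subseteq J$ and a curve $\ell^*$ to which Lemma \ref{comp} applies, with $\mu=\b$ and $|F|>\d|J'|$. The lemma gives $\theta\le3\b/\ep$ on $F$.

Next, $\|\g_z-\ell\|_I<\a\le\ep\b$. So $\ell$ itself competes in $A(z,J,\ep\b)\le\d^{5/4}$, and this gives the second inequality in \eqref{jw}. The first follows, since
\[
|J'\cap X_\b|\ge(\d-\d^{5/4})|J'|\ge\d|J'|/8 .
\]
Finally $x\in J'$ and $\theta(x)<\ep\b$. Hence $x\in Y_\b$, and \eqref{rank} holds.

By \eqref{sel2}, \eqref{quant}, \eqref{rank} and \eqref{moment},
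\[
\nu(S_n^{\rm jump})\lesssim\d^{-1/40}\int_{\B_n}(Dn+N)^{41/40}\lesssim n^2\d^{-1/40}\big(\d+\d^{23/160}\big)|I_0|\lesssim n^2\d^{1/10}|I_0| .
\]
This proves Proposition 1. \qed

\subsection{Proof of Proposition 2}

First let $z\in S_n^{\rm flat}\cup S_n^{\rm bent}$. Since $A(z,J_n,\ep\a)>\d^{5/4}$, Lemma \ref{comp} applies with $\b=\ep\a$, an interval $J$ with $I\subseteq J\subseteq J_n$, and $|F|>\d^{5/4}|J|$. By Lemma \ref{cross}(a),
\begin{equation}\label{close}
|V-\f_x'|\le C\ep\a\qquad\text{on }I .
\end{equation}
Since $\sup_I|\f_x'|\ge\a/32$, we conclude from \eqref{close} and Lemma \ref{comp} that
\begin{equation}\label{steady}
\a/64\le\sigma<\a/\ep,\qquad|\Theta-V|\le\ep^{1/2}\sigma\ \text{ on }F .
\end{equation}
In particular $V$ fits on $J$. By \eqref{remez}, the set $J\cap\{|V|\le2\ep^{1/2}\sigma\}$ has measure at most $\frac12\d^{5/4}|J|$ for $D$ large. On the rest of $F$ we have $\ep^{1/2}\sigma\le\theta\le2\sigma$. Therefore
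\begin{equation}\label{dense}
|J\cap X_\a|\ge\tfrac12\d^{5/4}|J| .
\end{equation}

Now fix one interval $\tilde J$ of the partition $\{J_{n-1}(x)\}$. Let $S_\a$ be the set of points of $S_n^{\rm flat}$ with $x\in\tilde J$ and angle $\a$. Let $\mathcal I_\a:=\{I(z):z\in S_\a\}$, and let $U_\a$ be the union of this finite family. The proposition follows from the two estimates
\begin{equation}\label{two}
\sum_\a|U_\a|\lesssim n\,\d^{-1/4}|\tilde J|,\qquad\nu(S_\a)\lesssim\d^{1/2}|U_\a| .
\end{equation}

\emph{The first estimate.} By \eqref{dense}, $|U_\a|\le2\d^{-5/4}|\tilde J\cap X_\a|$. If $S_{\a'}\ne\emptyset$ for some $\a'>3\a/\ep$, then $\tilde J\cap X_\a\subseteq\B_n$ by \eqref{quant}. The sum over these $\a$ is
\[
\lesssim n\,\d^{-5/4}|\tilde J\cap\B_n|\lesssim n\,\d^{-1/4}|\tilde J| .
\]
There are $\lesssim n$ other angles with $S_\a\ne\emptyset$. For them use $|U_\a|\le|\tilde J|$.

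\emph{The second estimate.} Partition $U_\a$ into the maximal dyadic intervals $P$ that contain no member of $\mathcal I_\a$. Fix one such $P$, and let $\hat P$ be its parent. Then $\hat P\supseteq I(z_0)$ for some $z_0=(x_0,y_0)\in S_\a$. Also, every member of $\mathcal I_\a$ that meets $P$ contains $\hat P$.

Let $S'$ be the set of $z\in S_\a$ such that $z=z_x(p)$ for some $p\in P\cap I(z)$. By Lemma \ref{cross}(b), applied for each $x$,
\begin{equation}\label{onP}
\int_Ph_{S_\a}(p,\ell(p))\,dp\le\frac C\a\int_{S'}\frac{dz}{|I(z)|} .
\end{equation}
We estimate the right side on the vertical line through $z_0$. Let $z\in S'$. Then $x_0\in\hat P\subseteq I(z)$. By Lemma \ref{cross}(a), for $z$ and for $z_0$,
\[
|\g_z(x_0)-y_0|\le|\g_z(x_0)-\ell(x_0)|+|\ell(x_0)-y_0|\le\a|\hat P| .
\]
By \eqref{transfer} and the same lemma,
\[
\theta_{\g_z}(x_0)\le\theta(x_0)+\|\g_z-\ell\|_{I(z)}<\a .
\]
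By \eqref{level} with $\ell^*=\g_z$, the set $I(z)\cap\{\theta_{\g_z}<\a\}$ has measure at most $2\d|I(z)|$. Hence $x_0\in R_n(z)$. The definition of $H_n$, \eqref{bilip} and \eqref{sel1} now give
\[
\int_{S'}\frac{dz}{|I(z)|}\le2\int_{|s-y_0|\le\a|\hat P|}H_n(x_0,s)\,ds\le4\a|\hat P|\,M_yH_n(z_0)\lesssim\a\,\d^{1/2}|P| .
\]
Insert this in \eqref{onP} and sum over $P$. This proves \eqref{two} and Proposition 2. \qed

\subsection{Proof of Proposition 3}

By \eqref{single} it suffices to count, for each $x$, the intervals $I$ that can occur.

For $z\in S_n^{\rm top}$ we have $x\in\B_n$ and $\ep_n<|I|\le\ep_{n-1}$. This leaves $D$ intervals.

Let $z\in S_n^{\rm bent}$, and suppose first that $\theta(x)>\ep\a$. Put $o(I):=\sup_I|\f_x'-\Theta(x)|$. Since $(x,I)$ is not flat,
\[
\theta(x)/2<o(I)\le\a<\theta(x)/\ep .
\]
The tame function $\f_x'-\Theta(x)$ vanishes at $x$. So \eqref{markov} gives $o(I)\le C\,o(I')\,|I|/|I'|$ whenever $x\in I\subseteq I'$. Thus the lengths that occur differ by a factor at most $C/\ep$. This leaves $\lesssim n$ intervals, and again $x\in\B_n$.

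Suppose next that $\theta(x)\le\ep\a$. Take $J$ and $V$ as in \eqref{close} and \eqref{steady}. Then $|V(x)|\le C\ep\a<\ep^{1/2}\sigma$. Since $V$ fits on $J$, this means that $x\in Z_n(J)$. By \eqref{close}, \eqref{markov} and \eqref{steady},
\[
\frac\a{64}\le\sup_I|V-V(x)|\le C\frac{|I|}{|J|}\sigma\le C\frac{|I|}{|J|}\frac\a\ep .
\]
So $c\ep|J|\le|I|\le|J|$. Each $J$ with $x\in Z_n(J)$ therefore accounts for $\lesssim n$ intervals $I$.

Adding the three counts and using Lemma \ref{pack}, we get
\[
\nu(S_n^{\rm top}\cup S_n^{\rm bent})\lesssim n|\B_n|+n\sum_{J\subseteq I_0}|Z_n(J)|\lesssim n\,\d|I_0| .
\]
This proves Proposition 3, and completes the proof of Theorem \ref{plane}. \qed

\section{\bf Remarks}

1) Several ideas come from earlier work. Deducing a weak type bound from an $L^2$ overlap estimate for a selected subfamily goes back to C\'ordoba and R.~Fefferman \cite{CF}. Selection by a directional maximal function, and the stopping time along a longer curve in the second estimate of \eqref{two}, are adapted from the covering argument of Lacey and Li \cite{LLK}; see also \cite{BT} and \cite{DGTZ}. The hypothesis of Lipschitz regularity in the vertical variable alone is that of \cite{DGTZ}. Definition \ref{mass} is modelled on C.~Fefferman's mass \cite{F} and on Lie's mass relative to an environment. The importance of its monotonicity across scales, which we use in \eqref{rank}, is stressed in \cite{L2}. Step 1 of Lemma \ref{pack} is the Johnson bound of coding theory, and \eqref{absorb} is the usual John--Nirenberg absorption.

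2) For straight lines, $V$ and $\f_x'$ are constants. Then $\Omega$ and $S_n^{\rm bent}$ are empty, and the mass could be measured along $\g_z$ alone. In higher degree that definition is inadequate. A curve may leave $\ell$ rapidly outside $I(z)$, so what it sees on larger intervals says nothing about $\ell$, and \eqref{quant} is lost. Allowing all nearby curves $\ell^*$ restores \eqref{quant}. The price is that $\ell^*$ may be nearly tangent to $\ell$ on $I(z)$ and far from it elsewhere. Lemma \ref{pack} shows that such tangencies fill at most a third of $I_0$, for an arbitrary measurable mismatch $\Theta$.

3) We do not prove strong $L^2$ bounds or bounds for $p<2$. We do not treat higher codimension, where the vertical average in Lemma \ref{cross}(c) would have a variable direction. Our argument also leaves open the $L^2$ boundedness of the short-range singular integral $H_Q$ under \eqref{lip} for $d\ge2$. That statement would contain both the $L^2$ Polynomial Carleson theorem and the theorem of \cite{OAI}.

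\end{document}
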